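# Galois conjugates of length spectra and a converse to Sunada's theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a converse to Sunada's theorem for hyperbolic surfaces whose lengths satisfy a gap condition under Galois conjugation. The condition holds for all finite covers of non-arithmetic Teichmüller curves and Hecke orbifolds, and for explicit commensurability classes of closed surfaces. For such a surface, the set of lengths determines the commensurability class, and every isospectral surface comes from Sunada's construction. In each of these classes the largest isospectral set of area at most $A$ has size $A^{\Theta(\log A)}$.

## 1. Introduction

Surfaces here are connected, orientable, hyperbolic and of finite area. Closed surfaces are compared with closed ones, and cusped surfaces with cusped ones. We write $\Lambda(X)$ for the lengths of the primitive closed geodesics of $X$, with multiplicities, and call $X$ and $Y$ *isospectral* if $\Lambda(X)=\Lambda(Y)$.

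Call $X$ and $Y$ a *Sunada pair* if they are uniformized by finite index subgroups $\Gamma_X,\Gamma_Y$ of a discrete group $\Delta\subset\operatorname{Isom}(\mathbb H)$ whose actions on $\Delta/\Gamma_X$ and $\Delta/\Gamma_Y$ have the same character. Sunada pairs are isospectral [Su]. This paper concerns two problems.

**Problem 1.** *Are isospectral surfaces commensurable? In the non-arithmetic case, are they Sunada pairs?*

**Problem 2.** *How large can a set of pairwise isospectral, non-isometric surfaces be?*

Reid [Re] proved that isospectral arithmetic surfaces are commensurable, and Prasad and Rapinchuk [PR] developed this into a general theory. Katz and McReynolds [KM] recently proved a converse to Vignéras' construction for certain congruence manifolds. Wolpert [Wo] showed that a generic surface has no isospectral partner (see also [BLS]), and Pesce [Pe] proved a converse to Sunada's theorem for generic metrics of variable curvature. Genericity arguments give no information about a specific non-arithmetic surface, such as a cover of a triangle orbifold.

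For Problem 2, Brooks, Gornet and Gustafson [BGG] constructed isospectral sets of size $g^{c\log g}$ in genus $g$. Parlier [Pa] lowered Buser's upper bound $e^{720g^2}$ [Bu] to $g^{154g}$, noted that his method extends to finite area, and raised the question of the true order of growth.

We solve both problems under a hypothesis that can be read from the lengths. Suppose that $e^\ell$ is algebraic for every $\ell\in\Lambda(X)$. Let $\sigma$ be an embedding of $\overline{\mathbb Q}$ into $\mathbb C$ or $\overline{\mathbb Q}_p$, and let $\beta>0$. The *conjugate length* and the *defect* of $\ell$ are
$$\ell^\sigma=\big|\log|\sigma(e^\ell)|\big|,\qquad w(\ell)=\beta\ell-\ell^\sigma .$$

**Definition 1.1.** Such a surface $X$ has a *Galois gap* if one of the following holds for some $\sigma$, $\beta$ and $\varepsilon>0$.

* $X$ has cusps, $\sigma$ is complex, $\beta=1$, and every closed geodesic has $w\ge\varepsilon$.
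* $X$ is closed, a finite non-empty set of primitive closed geodesics has $w=0$, and all other primitive closed geodesics have $w\geq\varepsilon$.

Since $w(n\ell)=nw(\ell)$, this is a property of the commensurability class.

**Theorem 1.2.** *Let $X$ have a Galois gap.*

1. *If $\Lambda(Y)$ and $\Lambda(X)$ contain the same values, multiplicities being ignored, then $Y$ is commensurable with $X$.*
2. *A surface $Y$ is isospectral to $X$ if and only if $X$ and $Y$ are a Sunada pair.*

**Theorem 1.3.** *There are universal constants $c,C>0$ such that the following holds. A surface of area $A$ with a Galois gap is isospectral to at most $A^{C\log A}$ surfaces. Conversely, for all sufficiently large $A$, any commensurability class with a Galois gap contains $A^{c\log A}$ pairwise isospectral, non-isometric surfaces of area at most $A$.*

For closed surfaces this says that the order of growth in these classes is $g^{\Theta(\log g)}$.

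**Theorem 1.4.** *The following surfaces have a Galois gap.*

1. *Every surface commensurable with a non-arithmetic Teichmüller curve, or with a non-arithmetic triangle orbifold having a cusp.*
2. *Every closed surface commensurable with the reflection orbifold of a right-angled pentagon with consecutive sides $s_1,\dots,s_5$, provided that $a=\sinh^2s_1$ and $b=\sinh^2s_3$ are rational and satisfy $|a|_p<1$ and $|b|_p=|1+b|_p=1$ for some odd prime $p$.*

The first item includes all covers of the Hecke orbifolds $(2,q,\infty)$ with $q\neq3,4,6$. The pentagons in the second item are dense among right-angled pentagons, and $a=3$, $b=1$ is an example.

We do not settle the two problems in general. In particular, we do not improve Parlier's bound for arithmetic surfaces, or for other surfaces without a gap.

The difficulty in Problem 1 is that two unrelated geodesics may have the same length by accident. The gap confines geodesics of bounded defect to finitely many families, each obtained by winding around cusps or geodesics of defect zero. Traces in such a family are polynomials or exponential polynomials in the winding numbers, and Diophantine arguments then exclude the accidents.

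Extremal length ratios come from Thurston [Th] and Guéritaud and Kassel [GK]. Traces along twisting families have been used to study length spectra in [GL], [MP] and [BCK], and related families of cusp excursions appear in McMullen's work [Mc2].

**Organization.** Section 2 sets up families of words. Section 3 describes geodesics of bounded defect. Section 4, the main step, finds geodesics that can be recognized from their length. Theorems 1.2, 1.3 and 1.4 are proved in Sections 5, 6 and 7. A lemma on finite groups is left to the appendix.

## 2. Preliminaries

Let $\Gamma\subset\mathrm{PSL}_2(\mathbb R)$ be a lattice, possibly with torsion, in a commensurability class with a gap. After conjugation its entries lie in a real number field, which $\sigma$ maps into a local field $F$. We represent elements by matrices up to sign, and write $\|\gamma\|_\sigma$ for the largest absolute value of an entry of $\sigma\gamma$. The spectral radius of $\sigma\gamma$ is $e^{\ell^\sigma(\gamma)/2}$ when $\gamma$ is hyperbolic, and is $1$ otherwise.

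In the cusped case the *extremal* elements of $\Gamma$ are the parabolic ones. In the closed case they are the hyperbolic elements with $w=0$. After decreasing $\varepsilon$, all other hyperbolic elements have $w\ge\varepsilon$.

A *family* of length $k$ consists of primitive extremal elements $a_1,\dots,a_k$ and an element $b\in\Gamma$. Its *words* are
$$\gamma(n)=a_1^{n_1}\cdots a_k^{n_k}b,\qquad n\in\mathbb Z^k .$$
It is *reduced* if no two consecutive terms of $a_1,\dots,a_k,ba_1b^{-1}$ have a common fixed point.

We can freeze an exponent, shift an exponent by an integer, or permute the factors cyclically. We can also merge consecutive factors with a common fixed point, since these are powers of one element. Each operation produces a family and preserves the conjugacy classes of the words concerned. Inverting the words produces a family with the order reversed.

Write $a_i=h_iT_ih_i^{-1}$, where $h_i\in\mathrm{SL}_2(\mathbb R)$ has algebraic entries and $T_i$ is specified below. Put $h_{k+1}=bh_1$ and $B_i=h_i^{-1}h_{i+1}$. Then $\gamma(n)$ is conjugate to $\prod_i T_i^{n_i}B_i$. Indices are taken modulo $k$.

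**The closed case.** Take $T_i=D(\lambda_i)$, where $D(x)=\operatorname{diag}(x,x^{-1})$ and $\lambda_i>0$. Index matrix entries by signs. With $x_i=\lambda_i^{n_i}$, the trace of $\gamma(n)$ is, up to sign,
$$P(x)=\sum_{e\in\{\pm\}^k}\ \prod_i x_i^{e_i}\,(B_i)_{e_ie_{i+1}}. \tag{2.1}$$
In a reduced family, all entries of all the $B_i$ are non-zero.

**The cusped case.** Inverting $a_i$ if necessary, take $T_i=u(1)$, where $u(z)=\left(\begin{smallmatrix}1&z\\0&1\end{smallmatrix}\right)$. The trace $P(n)$ has degree at most one in each variable. Its coefficient of $n_1\cdots n_k$ is $c_1\cdots c_k$, where $c_i$ is the lower left entry of $B_i$. This is non-zero exactly when the family is reduced. In that case the $h_i$ can be chosen so that
$$B_i=u(y_i)\begin{pmatrix}0&-1/c_i\\c_i&0\end{pmatrix}.$$
If $p_i$ is the fixed point of $a_i$, with $p_0=b^{-1}p_k$ and $p_{k+1}=bp_1$, then $y_i=h_i^{-1}p_{i+1}-h_i^{-1}p_{i-1}$. Put $d_i=c_i^{-2}$ and $z_i=n_i+y_i$. Multiplying out gives
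$$P(n)=\prod_i c_iz_i\cdot\sum_I\prod_{i\in I}\frac{-d_i}{z_iz_{i+1}}, \tag{2.2}$$
where $I$ ranges over the subsets of $\mathbb Z/k$ with no two consecutive elements.

In either case, a single monomial dominates the trace of a reduced family as all $n_i\to+\infty$, and the same is true after applying $\sigma$. Comparing these monomials shows that *$w(\gamma(n))$ stays bounded as all $n_i\to+\infty$.*

**Lemma 2.1.** *Take two families of length $k$, the second denoted with primes. Suppose that real diagonal matrices $\delta_i$ satisfy, in $\mathrm{PGL}_2(\mathbb R)$,*
$$B_i'=\delta_i^{-1}B_i\delta_{i+1},\qquad T_i'^{\,m_i}=\delta_i^{-1}T_i^{n_i}\delta_i .$$
*Then some isometry $g$ conjugates each $a_i^{n_i}$ to $a_i'^{\,m_i}$ and $b$ to $b'$, and hence $\gamma(n)$ to $\gamma'(m)$.*

*Proof.* Put $g=h_1'\delta_1^{-1}h_1^{-1}$. By induction $h_i'=gh_i\delta_i$ for $i\le k+1$, which gives the claims. ∎

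We will also use the following theorem.

**Theorem 2.2** (Laurent [La]). *Let $V$ be a subvariety of $(\mathbb C^*)^r$. The points of $V$ in a given finitely generated subgroup lie in finitely many cosets of subtori, each contained in $V$.*

## 3. Geodesics of bounded defect

### 3.1. Finitely many families

Fix a point $o\in\mathbb H$.

**Proposition 3.1.** *For each $W$ there are finitely many families whose words include every $\gamma\in\Gamma$ with*
$$\log\|\gamma\|_\sigma\ge\tfrac\beta2\,d(o,\gamma o)-W. \tag{3.1}$$
*Consequently, the hyperbolic elements of defect at most $W$ are conjugate to words in finitely many families.*

*Proof.* Since $w\ge0$, every $h\in\Gamma$ satisfies $|\sigma\operatorname{tr}h|\le2e^{\beta d(o,ho)/2}$. Apply this to the products of $h$ with four elements of $\Gamma$ that span the matrix algebra. This gives
$$\|h\|_\sigma\le Ce^{\beta d(o,ho)/2}\qquad(h\in\Gamma). \tag{3.2}$$

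Define an open subset $U$ of the unit tangent bundle $\Gamma\backslash\mathrm{PSL}_2(\mathbb R)$ as follows. In the cusped case, $U$ consists of the vectors based in small disjoint cusp neighborhoods. In the closed case, $U$ is a union of small disjoint tubular neighborhoods of the extremal periodic orbits. The complement of $U$ is compact.

Let $\gamma$ satisfy (3.1), put $L=d(o,\gamma o)$, and let $\xi(s)$, $0\le s\le L$, be the tangent vectors to the segment $[o,\gamma o]$.

*Claim.* If $s_1<\dots<s_r$ are times, at least $1$ apart, at which $\xi$ lies outside $U$, then $r$ is bounded independently of $\gamma$.

Choose $g_i\in\Gamma$ such that $\xi_i=g_i^{-1}\xi(s_i)$ lies in a fixed compact set. Choose a basis vector $x$ and a coordinate functional $f$ on $F^2$ with $|f(\sigma\gamma\,x)|=\|\gamma\|_\sigma$. Put $x_i=\sigma(g_i^{-1}\gamma)x$ and $f_i=f\circ\sigma g_i$. By (3.1) and (3.2),
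$$\|f_i\|\le C'e^{\beta s_i/2},\qquad \|x_i\|\le C'e^{\beta(L-s_i)/2},\qquad |f_i(x_i)|\ge e^{\beta L/2-W}.$$
Thus the first two inequalities are sharp up to bounded factors, and $x_i$ is uniformly transverse to $\ker f_i$.

Let $t_i$ be a largest coordinate of $x_i$. Let $M_i\in\mathrm{SL}_2(F)$ have first column $x_i/t_i$ and second column in $\ker f_i$. The triples
$$\big(\xi_i,\ M_i,\ \log|t_i|-\beta(L-s_i)/2\big)$$
then lie in a fixed compact set. If $r$ is large, there are $i<j$ whose triples are as close as we wish, with $s=s_j-s_i$ as large as we wish. The element $h=g_i^{-1}g_j$ satisfies
$$h=\xi_i\,D(e^{s/2})\,\xi_j^{-1},\qquad \sigma h=M_i\,D(t_i/t_j)\,M_j^{-1}.$$
Taking traces gives $\ell(h)=s+o(1)$ and $\ell^\sigma(h)=\beta s+o(1)$. Moreover, the axis of $h$ has a tangent vector close to $\xi_i$. So $w(h)<\varepsilon$. This is impossible in the cusped case. In the closed case it makes $h$ extremal, which contradicts $\xi_i\notin U$. The claim follows.

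The segment therefore splits into boundedly many pieces, each of which has bounded length, stays in one horoball, or follows one extremal axis. Hence
$$\gamma=b_0a_1^{m_1}b_1\cdots a_k^{m_k}b_k,$$
with $k$ bounded and with the $a_j$ and $b_j$ in finite sets. Moving the $b_j$ to the right gives a word in one of finitely many families.

Finally, every hyperbolic element has a conjugate whose axis passes within bounded distance of $o$. If its defect is bounded, this conjugate satisfies (3.1) with a bounded constant. ∎

### 3.2. The skeleton

In the closed case, the *skeleton* $\mathcal E$ of $\Gamma$ is the set of extremal axes.

In the cusped case, let $a,a'$ be primitive parabolic elements with fixed points $p\ne p'$. Then $\operatorname{tr}(a^na'^n)=\pm(2-c^2n^2)$, where $c$ is the lower left entry of the matrix $B$ relating them. Put $d=c^{-2}$ and
$$w(p,p')=\lim_{n\to\infty}w(a^na'^n)=2\log|\sigma(d)/d|\ \ge\varepsilon .$$
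This number does not change if $a$ and $a'$ are replaced by powers. Let $w_0=w_0(\Gamma)$ be its infimum over all pairs. The *skeleton* $\mathcal E$ is the set of geodesics $(p,p')$ with $w(p,p')<\frac32w_0$.

In both cases $\mathcal E$ is non-empty and is defined through lengths alone. Lattices whose intersection has finite index in both therefore have the same skeleton.

**Lemma 3.2.** *The skeleton consists of finitely many $\Gamma$-orbits.*

*Proof.* Only the cusped case needs proof. Each orbit has a representative $(p,\gamma p')$, with $p,p'$ in a fixed finite set of cusps. Multiplying $\gamma$ by parabolic elements on both sides, we may assume that $d(o,\gamma o)\le2\log|c|+C$. Also $\|\gamma\|_\sigma$ is at least a constant times $|\sigma c|$, and $|c/\sigma c|$ is bounded on $\mathcal E$. So (3.1) holds with a uniform constant.

Suppose there are infinitely many orbits. After passing to a subsequence, they are represented by words $a_1^{m_1}\cdots a_r^{m_r}b$ of one family, with all $|m_j|\to\infty$. Choose such a sequence with $r\geq1$ minimal. Consecutive points among $p,p_1,\dots,p_r,bp'$ are then distinct, since otherwise a factor could be merged or removed.

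If $c_0,\dots,c_r$ belong to these consecutive pairs, then $c\sim c_0\cdots c_r\,m_1\cdots m_r$, and likewise after applying $\sigma$. Hence $w(p,\gamma p')$ tends to the sum of the defects of the $r+1$ pairs. This sum is at least $2w_0$, a contradiction. ∎

**Lemma 3.3.** *Let $S$ be a set of geodesics, two of which have no common endpoint. The isometries $g$ with $gS\subset\mathcal E$ form finitely many cosets $\Gamma g$.*

*Proof.* The skeleton is locally finite, and the geodesics of $\mathcal E$ that enter a sufficiently deep cusp horoball all end at that cusp. So two geodesics of $\mathcal E$ with no common endpoint, at a given distance, have their crossing point or common perpendicular in a set that is compact modulo $\Gamma$. There are finitely many orbits of such pairs. The image of one such pair determines $g$ up to finitely many choices. ∎

## 4. Recognizing a geodesic from its length

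Let $\Gamma$ and $\Gamma'$ have gaps with the same $\sigma$ and $\beta$, and let $\mathcal E,\mathcal E'$ be their skeleta. Assume that both are cocompact, or that both have cusps and $w_0(\Gamma)\le w_0(\Gamma')$.

**Proposition 4.1.** *Let $S\subset\mathcal E$ be finite, let $\Gamma_0\subset\Gamma$ have finite index, and let $b\in\Gamma$. There is a hyperbolic element $\gamma\in\Gamma_0b$ with the following property. Every $\gamma'\in\Gamma'$ with $\ell(\gamma')=\ell(\gamma)$ equals $g\gamma^{\pm1}g^{-1}$ for some isometry $g$ with $gS\subset\mathcal E'$.*

We will take $\gamma=\gamma(n)$ in a reduced family $(a_1,\dots,a_k;b)$ with $k\ge4$. The exponents will be large and sufficiently divisible, so that $\gamma\in\Gamma_0b$. Call an element of $\Gamma'$ with the same length a *partner* of $\gamma(n)$. The defects are bounded, so Proposition 3.1 places all partners, up to conjugacy, in a finite list of families of $\Gamma'$.

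### 4.1. Closed surfaces

Choose the family so that the axes of the $a_i$ include $S$. Fix a family in the list, with trace $P'(y)$, where $y_j=\mu_j^{m_j}$. A partner in this family gives a solution of $P(x)^2=P'(y)^2$ in a finitely generated group. By Theorem 2.2, these solutions lie in finitely many cosets $Z$ on which $P=\pm P'$.

A coset that does not project onto the $x$-torus confines $n$ to an affine hyperplane. We choose $n$ outside these finitely many hyperplanes.

Consider any other coset $Z$ containing a solution. On $Z$, the coordinates $x_i$ and $y_j$ are constant multiples of characters $\xi_i$ and $\eta_j$, and the $\xi_i$ are independent. Freeze the factors with $\eta_j=0$, merge consecutive factors with the same axis, and repeat. At least $k$ factors remain, because $P$ depends on $k$ independent characters. We obtain a reduced family with all $\eta_j\ne0$.

*Step 1: each $y_j$ depends on one $x_i$.* By (2.1), the Newton polytopes of $P$ and $P'$ on $Z$ are
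$$\sum_i[-\xi_i,\xi_i]\qquad\text{and}\qquad\sum_j[-\eta_j,\eta_j].$$
Indeed, each vertex comes from a unique choice of signs, whose coefficient is non-zero. The polytopes are equal, so each $\eta_j$ is parallel to some $\xi_i$.

After inverting some $a_j'$, the indices $j$ are partitioned into non-empty sets $J_1,\dots,J_k$ with
$$y_j=\kappa_jx_i^{\theta_j}\quad(j\in J_i),\qquad \theta_j\in\mathbb Q_{>0},\qquad \sum_{j\in J_i}\theta_j=1 .$$
We regard $P=\pm P'$ as an identity of Laurent polynomials in roots $x_i^{1/q}$.

*Step 2: the $J_i$ are consecutive arcs.* Take the leading coefficient in all variables except $x_i$ and $x_{i+1}$. For $P$, the result is a monomial times
$$(A_1x_i^2+A_2)\,x_{i+1}^2+(A_3x_i^2+A_4).$$
All the $A_l$ are non-zero, and $A_1A_4\ne A_2A_3$ because $\det B_i\neq0$. By Eisenstein's criterion at a root of $A_3x_i^2+A_4$, this polynomial is irreducible in $x_i^{1/q},x_{i+1}^{1/q}$.

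For $P'$, the result is a product with one factor for each maximal arc of $J_i\cup J_{i+1}$ in the cyclic order. None of these factors is a monomial. Hence $J_i\cup J_{i+1}$ is a single arc. Since $k\ge4$, each $J_i$ is itself an arc, and the arcs occur in cyclic order or in its reverse.

*Step 3: each $J_i$ has one element.* Let $Q(x_i)=D(y_j)B_j'\cdots D(y_{j'})$ be the product along $J_i$, and write $P'=\operatorname{tr}(QQ^*)$. Take extreme coefficients of $Q^*$ in the other variables, using either extreme for each of $x_{i-1}$ and $x_{i+1}$. The four resulting matrices span the matrix algebra. Since $P$ involves only the powers $x_i^{\pm1}$, so does every entry of $Q$.

These two powers arise only from constant choices of signs, which contribute to diagonal entries. Thus $Q_{+-}=0$. If $J_i$ had at least two elements, however, the signs $(+,\dots,+,-)$ would give the unique highest term of $Q_{+-}$, with non-zero coefficient. So $|J_i|=1$.

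*Step 4: constructing $g$.* After a cyclic permutation, and inversion of the partner if necessary, we have $\mu_i^{m_i}=\kappa_i\lambda_i^{n_i}$, where $\kappa_i$ depends only on $Z$. If $\lambda_i$ and $\mu_i$ are multiplicatively independent, at most one value of $n_i$ is possible, and we avoid it. Otherwise, sufficient divisibility of $n_i$ makes $\lambda_i^{n_i}$ an integral power of $\mu_i$. Shifting $m_i$, we may then assume that $\kappa_i=1$.

Now $P=\pm P'$ as polynomials in $x$. Let $\rho_i(e,e')=(B_i')_{ee'}/(B_i)_{ee'}$. By (2.1), the product $\prod_i\rho_i(e_i,e_{i+1})$ does not depend on the signs. Changing only $e_i$ shows that
$$\frac{\rho_{i-1}(e,+)}{\rho_{i-1}(e,-)}=\frac{\rho_i(-,e')}{\rho_i(+,e')}$$
for all $e,e'$. Call this common value $t_i$. Lemma 2.1 applies with $\delta_i=\operatorname{diag}(t_i,1)$. The resulting isometry takes the axis of each $a_i$ to an extremal axis of $\Gamma'$, as required. ∎

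### 4.2. Surfaces with cusps

Here the exponents enter polynomially, and a counting argument replaces Theorem 2.2. A superscript $\sigma$ on a polynomial means that $\sigma$ is applied to its coefficients.

*Step 1: choosing the family.* We require that $k$ is even, that the geodesics $(p_1,p_2),(p_3,p_4),\dots$ belong to $\mathcal E$ and include $S$, and that
$$\sigma y_i\ne y_i\quad\text{for all }i. \tag{4.1}$$
To arrange this, enlarge $S$ to contain at least two geodesics, list them, and insert after each one a translate $hE$ of a fixed $E\in\mathcal E$. The pairs $(h,\sigma h)$, $h\in\Gamma$, are Zariski dense in $\mathrm{PGL}_2(\mathbb C)^2$. Otherwise Goursat's lemma would give $\ell^\sigma=\ell$. Reducedness and (4.1), at the four vertices affected by $hE$, are non-empty Zariski open conditions on $(h,\sigma h)$. So they can be satisfied.

For a family in the list, with trace $P'(m)$, put $\Pi'=P'/\prod m_j$. Define $\Pi=P/\prod n_i$ similarly. These are polynomials in the reciprocals of the variables.

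We may assume that every family in the list is reduced and is used only when all $|m_j|\ge m_0$. Here $m_0$, which depends on the family, is so large that $\Pi'$ and $\Pi'^\sigma$ differ from their constant terms by at most half, whenever all reciprocals have modulus at most $1/m_0$. This is achieved by merging factors, freezing the small exponents, and inducting on the length. In particular, $|P'(m)|\asymp\prod|m_j|$.

Let $K$ bound the lengths of the families in the list. Fix a large constant $\tau$ and put $\alpha_i=\tau^{(K+1)(i-1)}$. For large $N$, let $\mathcal B_N$ be the box of integer vectors with
$$N^{\alpha_i}\le n_i\le2N^{\alpha_i}.$$

*Step 2: $n$ is a rational function of $m$.* Suppose that $n\in\mathcal B_N$ and $P(n)=\pm P'(m)$. Applying $\sigma$ and cross-multiplying gives
$$\Pi^\sigma(n)\,\Pi'(m)-\Pi'^\sigma(m)\,\Pi(n)=0. \tag{4.2}$$
Fix $i<k$. One of the $K+1$ intervals $(N^{\tau^r\alpha_i},N^{\tau^{r+1}\alpha_i}]$, $0\le r\le K$, contains no $|m_j|$. Write it as $(H,H^\tau]$. Every variable is then either *small*, of modulus at most $2H$, or *large*, of modulus at least $H^\tau$. The small $n$-variables are $n_1,\dots,n_i$.

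Replace the reciprocals of the large variables by zero in (4.2). The left side becomes a number of modulus $O(H^{-\tau})$. This number lies in a fixed number field and has height at most $H^{O(1)}$, with exponent independent of $\tau$. By Liouville's inequality it is zero if $\tau$ was chosen large enough. For $i=k$, use (4.2) without truncation.

The truncation of $\Pi$ has the form $A_0+A_1/n_i$. As $N\to\infty$,
$$A_0\,\sigma A_1-A_1\,\sigma A_0\longrightarrow c\,\sigma(c)\,(\sigma y_i-y_i)\ne0,\qquad c=c_1\cdots c_k .$$
The truncation of $\Pi'$ is non-zero. The truncated equation is therefore a non-trivial linear equation for $1/n_i$. By induction on $i$,
$$n_i=R_i(m),$$
where $R_i$ is a rational function, defined at $m$, from a finite collection independent of $N$.

*Step 3: for most $n$, all partners have the expected shape.* Call a partner *regular* if it or its inverse is conjugate to a word $\gamma'(m)$ in a reduced family of length $k$, with
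$$n_i+y_i=q_i(m_i+y_i'),\qquad d_i=q_iq_{i+1}d_i',\qquad q_i\in\mathbb Q^*,\qquad|\sigma y_i'-y_i'|\le C_0. \tag{4.3}$$
The constant $C_0$, which depends only on the list, is specified below. We claim that only $o(|\mathcal B_N|)$ vectors $n\in\mathcal B_N$ have an irregular partner.

Suppose otherwise, along a sequence of values of $N$, and choose one irregular partner for each such $n$. By the pigeonhole principle we can fix the family, the sign, the functions $R_i$, and the dyadic sizes $M_j$ of the $m_j$. This loses only a power of $\log N$. We have $\prod M_j\asymp|\mathcal B_N|$, and distinct vectors $n$ give distinct vectors $m$.

Pass to a subsequence on which each $\log M_j/\log N$ converges. Freeze the variables for which the limit is zero, again by the pigeonhole principle. We are left with a set $\mathcal M$ of density $N^{-o(1)}$ in a box whose sides are all at least $N^\eta$, for some fixed $\eta>0$.

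The frozen family, whose trace we still call $P'$, is reduced because its top coefficient is non-zero. Each $y_j'$ is the ratio of the coefficient of $1/m_j$ in $\Pi'$ to its constant term. By the choice of $m_0$, both $y'_j$ and $\sigma y'_j$ are bounded in terms of the list. This determines $C_0$.

A non-zero polynomial of bounded degree vanishes on a proportion $O(N^{-\eta})$ of the box, so it cannot vanish on $\mathcal M$. Consequently, for large $N$,
$$P(R_1,\dots,R_k)=\pm P' \tag{4.4}$$
identically in the remaining variables. Also, each $R_i$ agrees with its Galois conjugates, so it is defined over $\mathbb Q$.

We next show that $R_i$ is a polynomial. Write $R_i=F_1/F_2$ with coprime integer polynomials of bounded degree. By Gelfond's inequality for heights of factors, their coefficients may be taken to be $N^{O(1)}$. Suppose that $F_2$ involves $m_j$, and let $G\neq0$ be the resultant of $F_1$ and $F_2$ in $m_j$. On $\mathcal M$ the value $R_i(m)$ is an integer, so $F_2(m)$ divides $G(m)$.

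Fix the other variables, outside the zero sets of $G$ and of the leading coefficient of $F_2$. The divisor bound leaves $N^{o(1)}$ possible values of $F_2(m)$, and hence of $m_j$. So $\mathcal M$ has density at most $N^{-\eta+o(1)}$, a contradiction.

No $R_i$ is constant, because $\mathcal M$ gives $|\mathcal B_N|N^{-o(1)}$ distinct vectors $n$. For any set $I$, the coefficient of $\prod_{i\in I}n_i$ in $P$, viewed as a polynomial in the other variables, is non-zero on $\mathcal B_N$. Taking the degree of (4.4) in $m_j$ therefore gives
$$\sum_i\deg_{m_j}R_i=1 .$$
Thus the variables are partitioned into non-empty sets $J_1,\dots,J_k$, and $R_i$ is a polynomial in those of $J_i$, of degree one in each. Comparing top terms shows that $R_i$ contains their full product.

Divide both sides of (4.4) by their top terms, and expand their logarithms in the reciprocals $1/m_j$. On the right, (2.2) shows that the coefficient of $1/m_j$ is $y_j'$. The coefficient of $1/(m_jm_{j+1})$ is $-d_j'\ne0$, and that of $1/(m_jm_l)$ is zero for distinct non-adjacent $j,l$.

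On the left, variables from different sets $J_i$ are coupled only through the terms
$$\frac{-d_i}{(R_i+y_i)(R_{i+1}+y_{i+1})}$$
and their products. The series $1/(R_i+y_i)$ is divisible by $\prod_{j\in J_i}m_j^{-1}$. So two adjacent variables can lie in different sets only if both sets are singletons with consecutive indices. Every $J_i$ has an element adjacent to its complement. Hence all the $J_i$ are singletons, and they occur in cyclic order or in its reverse.

After a cyclic permutation and possibly an inversion, $R_i=q_im_i+r_i$ with rational coefficients. Comparing the coefficients just computed gives (4.3). The chosen partners are therefore regular, and this contradiction proves the claim.

*Step 4: the $q_i$ lie in a finite set.* By (4.3),
$$\sigma y_i-y_i=q_i(\sigma y_i'-y_i'). \tag{4.5}$$
Together with (4.1), this bounds every $|q_i|$ from below.

For odd $i$, the ratio $d_i'/d_i$ is rational. Thus $w(p_i',p_{i+1}')=w(p_i,p_{i+1})$, and $(p_i',p'_{i+1})\in\mathcal E'$. By Lemma 3.2, $d_i'$ takes finitely many values for odd $i$, so $q_iq_{i+1}$ is bounded for these $i$. It follows that all the $q_i$ are bounded, and then that all the $c_i'$ are bounded.

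Only finitely many $\Gamma'$-orbits of ordered pairs of cusps have bounded $c'$. The orbits of the two pairs adjacent to $p_i'$ determine $y_i'$ modulo $\mathbb Z$. So $\sigma y_i'-y_i'$ takes finitely many values, and by (4.5) so does $q_i$. This finite set does not depend on $N$.

*Step 5: constructing $g$.* The vectors $n\in\mathcal B_N$ whose coordinates lie in $q\mathbb Z$ for every $q$ in this finite set, and for which all $a_i^{n_i}\in\Gamma_0$, have density bounded away from zero. By Step 3, one of them has only regular partners.

For any of its partners, shift the exponents so that $m_i=n_i/q_i$ and $y_i'=y_i/q_i$. By (4.3), Lemma 2.1 applies with $\delta_i=\operatorname{diag}(q_i,1)$. The resulting isometry takes each $p_i$ to $p_i'$. By Step 4, it takes $S$ into $\mathcal E'$. This completes the proof of Proposition 4.1. ∎

## 5. Commensurability and Sunada pairs

*Proof of Theorem 1.2 (1).* Let $\Gamma$ and $\Gamma'$ uniformize $X$ and $Y$. Both have gaps with the same $\sigma$ and $\beta$. In the cusped case, exchange them if necessary so that $w_0(\Gamma)\le w_0(\Gamma')$.

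Exhaust $\mathcal E$ by finite sets $S_1\subset S_2\subset\cdots$, where $S_1$ contains two geodesics with no common endpoint. Put
$$G_j=\{g\in\operatorname{Isom}(\mathbb H):gS_j\subset\mathcal E'\}.$$
Every translation length in $\Gamma$ occurs in $\Gamma'$, so Proposition 4.1 shows that $G_j$ is non-empty. By Lemma 3.3, the sets $\Gamma'\backslash G_j$ are finite. They decrease, so for large $j$ we have
$$G_j=G_\infty:=\{g:g\mathcal E\subset\mathcal E'\}\neq\emptyset .$$
The group $\Gamma$ acts on the finite set $\Gamma'\backslash G_\infty$ by right multiplication. For any $g\in G_\infty$, a finite index subgroup of $\Gamma$ therefore lies in $g^{-1}\Gamma'g$. Both groups are lattices, so they are commensurable. ∎

Let $\Delta$ be the stabilizer of $\mathcal E$ in $\operatorname{Isom}(\mathbb H)$, and let $\Delta^+$ be its orientation preserving subgroup. By Lemma 3.3, $\Gamma$ has finite index in $\Delta$. Commensurable lattices have the same skeleton, so $\Delta$ is the commensurator of $\Gamma$ and contains every lattice in $\mathrm{PSL}_2(\mathbb R)$ commensurable with $\Gamma$.

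**Lemma 5.1.** *Every coset $\Gamma_0b$ of a finite index subgroup of $\Delta^+$ contains a hyperbolic element $\gamma$ such that all elements of $\Delta^+$ of length $\ell(\gamma)$ are conjugate in $\Delta$ to $\gamma^{\pm1}$.*

*Proof.* Run the preceding argument with both lattices equal to $\Delta^+$. Every element of $G_\infty$ commensurates $\Delta^+$, so $G_j=\Delta$ for large $j$. Apply Proposition 4.1 with $S=S_j$. ∎

*Proof of Theorem 1.2 (2).* For a torsion-free finite index subgroup $\Gamma\subset\Delta^+$, let $\chi_\Gamma$ be the character of $\Delta$ acting on $\Delta/\Gamma$. Let $\Sigma_\Gamma(\ell)$ be the sum, over conjugacy classes of length $\ell$ in $\Gamma$, of the length of the underlying primitive geodesic. The function $\Sigma_\Gamma$ and the length spectrum determine each other.

The $\Gamma$-classes inside the $\Delta$-class of a hyperbolic element $\gamma$ correspond to the orbits of the centralizer of $\gamma$ on its fixed points in $\Delta/\Gamma$. The size of each orbit is proportional to the corresponding primitive length. Hence
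$$\Sigma_\Gamma(\ell)=\sum_{[\gamma]}\kappa_\gamma\,\chi_\Gamma(\gamma). \tag{5.1}$$
The sum is over the $\Delta$-classes of elements of $\Delta^+$ of length $\ell$, and the weights $\kappa_\gamma>0$ do not depend on $\Gamma$. This is Sunada's argument, and it shows that equal characters give equal spectra.

Conversely, let $Y$ be isospectral to $X$. By part (1), we may assume that $\Gamma_X,\Gamma_Y\subset\Delta^+$. Choose a finite index normal subgroup $\Gamma_0$ of $\Delta$ contained in both. For $b\in\Delta^+$, take $\gamma\in\Gamma_0b$ as in Lemma 5.1. Only the classes of $\gamma^{\pm1}$ contribute to (5.1) at $\ell(\gamma)$, and permutation characters are invariant under inversion. Therefore
$$\chi_{\Gamma_X}(b)=\chi_{\Gamma_X}(\gamma)=\chi_{\Gamma_Y}(\gamma)=\chi_{\Gamma_Y}(b).$$
Both characters vanish outside $\Delta^+$, so they are equal. ∎

## 6. Counting isospectral surfaces

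*Proof of Theorem 1.3.* By Section 5, every surface isospectral to $X$ is uniformized by a subgroup of $\Delta$ with character $\chi_{\Gamma_X}$. All these subgroups contain the kernel of that character, so they correspond to subgroups of one finite group. Their index is $n\le42A/\pi$, since a discrete group of isometries of $\mathbb H$ has coarea at least $\pi/42$. Lemma A.1 gives the upper bound.

For the lower bound we use the Heisenberg groups of [BGG]. Let $\mathcal H_m$ be the set $\mathbb F_{2^m}^3$ with product
$$(x,y,z)(x',y',z')=(x+x',\,y+y',\,z+z'+xy').$$
It is generated by $2m$ elements. Each additive map $f:\mathbb F_{2^m}\to\mathbb F_{2^m}$ defines a subgroup $\{(x,0,f(x))\}$ of index $4^m$. For $x\ne0$, the elements $(x,0,z)$ form a single conjugacy class as $z$ varies. Thus all $2^{m^2}$ of these subgroups have the same permutation character.

A fixed surface in the given commensurability class has a cover of degree $O(m)$ whose fundamental group maps onto a free group of rank $2m$, and hence onto $\mathcal H_m$. Pulling back gives $2^{m^2}$ subgroups of $\Delta$, of index $O(m4^m)$, with the same character.

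Two of the resulting surfaces are isometric only if their groups are conjugate in $\Delta$. Each group has $O(m4^m)$ conjugates. We obtain $2^{m^2-O(m)}$ isospectral, non-isometric surfaces of area $O(m4^m)$, which proves the lower bound. ∎

## 7. Surfaces with a Galois gap

### 7.1. Teichmüller curves and triangle groups

*Proof of Theorem 1.4 (1).* Let $\Gamma$ be the group of the Teichmüller curve or triangle orbifold. Its traces are algebraic integers. Since it is non-arithmetic, their squares are not all rational [Ta]. Choose a complex embedding $\sigma$ that moves one of these squares.

These groups admit *modular embeddings*: after conjugation, $\sigma\Gamma$ acts on $\mathbb H$, and there is a holomorphic or antiholomorphic map $f:\mathbb H\to\mathbb H$ with
$$f\circ\gamma=\sigma(\gamma)\circ f\qquad(\gamma\in\Gamma).$$
This is due to Cohen and Wolfart [CW] for triangle groups, and to McMullen [Mc1] and Möller [Mö] for Teichmüller curves.

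The map $f$ is not an isometry, because $\sigma$ does not preserve squared traces. By the Schwarz–Pick lemma, $\|df\|<1$ everywhere. There is a compact subset of $\Gamma\backslash\mathbb H$ in which every closed geodesic spends at least a fixed positive length. On this subset, $\|df\|$ is bounded away from $1$. Since $\ell^\sigma$ is at most the length of the image of the geodesic, $\ell^\sigma\le\ell-\varepsilon$ for some $\varepsilon>0$. ∎

### 7.2. Right-angled pentagons

*Proof of Theorem 1.4 (2).* The pentagon identities $\sinh s_i\sinh s_{i+1}=\cosh s_{i+3}$ give
$$(\sinh^2s_1,\dots,\sinh^2s_5)=\Big(a,\ \frac{1+a+b}{ab},\ b,\ \frac{1+a}b,\ \frac{1+b}a\Big).$$
Let $v_i\in\mathbb R^{2,1}$ be the unit normal to the $i$th side, and let $r_i$ be the reflection in that side. Adjacent normals are orthogonal, and $\langle v_{i-1},v_{i+1}\rangle=-\cosh s_i$.

Let $\sigma$ be $p$-adic and put $M=|a|_p^{-1}>1$. The products $\langle v_1,v_3\rangle$ and $\langle v_1,v_4\rangle$ have $\sigma$-absolute value $M^{1/2}$. All other products have $\sigma$-absolute value at most $1$.

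The trace on $\mathbb R^{2,1}$ of a word in the $r_i$ is an integer combination of cyclic products of these numbers. For a hyperbolic element it equals $1+2\cosh\ell$. So $e^\ell$ is algebraic, and a word containing $r_1$ exactly $\nu$ times has $\ell^\sigma\le\nu\log M$.

Call the translates of the line containing the first side *walls*. Walls are pairwise disjoint. A closed geodesic that crosses $\nu$ walls per period is represented by a word with $\nu$ occurrences of $r_1$.

A segment joining two distinct walls, when folded into the pentagon, must reach side $3$ or side $4$ and return to side $1$. Its length is therefore at least $2s$, where $s=\min(s_2,s_5)$. With $\beta=(\log M)/(2s)$ we obtain
$$w\ge\beta(\ell-2s\nu)\ge0 .$$
If $s=s_2$, the element $r_1r_3$ has length $2s$ and trace $4\cosh^2s_2-1$, whose $p$-adic absolute value is $M$. So its defect is zero. If $s=s_5$, the same holds for $r_1r_4$.

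Suppose now that a closed geodesic has sufficiently small defect. Then $\nu>0$, since otherwise $w\geq\beta\ell$. Every segment between successive walls has length close to $2s$. By discreteness, it lies close to a common perpendicular of length exactly $2s$. These perpendiculars form finitely many orbits, so their feet form a uniformly discrete set. Successive perpendiculars must therefore continue one another.

The geodesic stays within bounded distance of the resulting line, and so equals it. Only finitely many primitive closed geodesics arise in this way. Decreasing $\varepsilon$ gives the gap. ∎

## Appendix A. Subgroups with a given permutation character

We use a theorem of Pyber, which relies on the classification of finite simple groups (see [Lu] and [LPS]). It states that there is an absolute constant $B$ such that a finite group has at most $m^B$ core-free maximal subgroups of index $m$.

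**Lemma A.1.** *Let $V$ be an $n$-dimensional complex representation of a finite group $Q$. At most $n^{O(\log n)}$ subgroups $H$ satisfy $\mathbb C[Q/H]\cong V$.*

*Proof.* Choose a chain $H=H_0<H_1<\dots<H_r=Q$ in which each group is maximal in the next. Then $r\le\log_2n$. It suffices to show that $L=H_{i+1}$ leaves at most $n^{O(1)}$ choices for $M=H_i$.

The representation $\mathbb C[L/M]$ is contained in the restriction to $L$ of $\mathbb C[Q/M]$, and hence in the restriction of $V$. Let $V_0$ be a non-trivial irreducible constituent of $\mathbb C[L/M]$. A normal subgroup of $L$ not contained in $M$ is transitive on $L/M$, so it fixes only the constant functions. It follows that the kernel of $V_0$ is exactly the core of $M$ in $L$.

There are at most $n$ choices for $V_0$, and so for this core. Modulo the core, $M$ is a core-free maximal subgroup of index at most $n$. Pyber's theorem leaves at most $n^{B+1}$ choices for it. ∎

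## References

[BCK] H. Baik, I. Choi, D. M. Kim, *Simple length spectra as moduli for hyperbolic surfaces and rigidity of length identities*, arXiv:2012.05652.

[BLS] L. Battista, N. Le Quellec, J. Souto, *A theorem of Wolpert, and some variations*, arXiv:2607.12977.

[BGG] R. Brooks, R. Gornet, W. H. Gustafson, *Mutually isospectral Riemann surfaces*, Adv. Math. 138 (1998).

[Bu] P. Buser, *Geometry and spectra of compact Riemann surfaces*, Birkhäuser, 1992.

[CW] P. Cohen, J. Wolfart, *Modular embeddings for some non-arithmetic Fuchsian groups*, Acta Arith. 56 (1990).

[GL] S. Geninska, E. Leuzinger, *A geometric characterization of arithmetic Fuchsian groups*, Duke Math. J. 142 (2008).

[GK] F. Guéritaud, F. Kassel, *Maximally stretched laminations on geometrically finite hyperbolic manifolds*, Geom. Topol. 21 (2017).

[KM] J. Katz, D. B. McReynolds, *Isospectral congruence manifolds, spectral rigidity, and a converse to Vignéras*, arXiv:2610.39874.

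[La] M. Laurent, *Équations diophantiennes exponentielles*, Invent. Math. 78 (1984).

[LPS] M. W. Liebeck, L. Pyber, A. Shalev, *On a conjecture of G. E. Wall*, J. Algebra 317 (2007).

[Lu] A. Lubotzky, *The expected number of random elements to generate a finite group*, J. Algebra 257 (2002).

[Mc1] C. T. McMullen, *Billiards and Teichmüller curves on Hilbert modular surfaces*, J. Amer. Math. Soc. 16 (2003).

[Mc2] C. T. McMullen, *Modular symbols for Teichmüller curves*, J. Reine Angew. Math. 777 (2021).

[MP] G. McShane, H. Parlier, *Multiplicities of simple closed geodesics and hypersurfaces in Teichmüller space*, Geom. Topol. 12 (2008).

[Mö] M. Möller, *Variations of Hodge structures of a Teichmüller curve*, J. Amer. Math. Soc. 19 (2006).

[Pa] H. Parlier, *Interrogating surface length spectra and quantifying isospectrality*, arXiv:1611.02040.

[Pe] H. Pesce, *Une réciproque générique du théorème de Sunada*, Compositio Math. 109 (1997).

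[PR] G. Prasad, A. S. Rapinchuk, *Weakly commensurable arithmetic groups and isospectral locally symmetric spaces*, Publ. Math. IHÉS 109 (2009).

[Re] A. W. Reid, *Isospectrality and commensurability of arithmetic hyperbolic 2- and 3-manifolds*, Duke Math. J. 65 (1992).

[Su] T. Sunada, *Riemannian coverings and isospectral manifolds*, Ann. of Math. 121 (1985).

[Ta] K. Takeuchi, *A characterization of arithmetic Fuchsian groups*, J. Math. Soc. Japan 27 (1975).

[Th] W. P. Thurston, *Minimal stretch maps between hyperbolic surfaces*, arXiv:math/9801039.

[Wo] S. Wolpert, *The length spectra as moduli for compact Riemann surfaces*, Ann. of Math. 109 (1979).
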